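\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbf B}
\newcommand{\MM}{\mathbf M}
\newcommand{\pp}{\mathbf p}
\newcommand{\mc}{\mathbf H}
\newcommand{\err}{\mathfrak e}
\newcommand{\AQ}{\mathcal A_Q}
\newcommand{\GG}{\mathcal G}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\gr}{graph}

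\begin{document}
\title{Mass-minimizing surfaces in Hilbert space are classical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a two-dimensional mass-minimizing integral current in a real Hilbert space of finite or infinite dimension. We prove that the interior singularities of $T$ are isolated, and that near each of them $T$ is a finite sum of branched minimal discs. This extends the Almgren--Chang theorem to infinite codimension, where Ambrosio, De Lellis, and Schmidt ('18) had shown that the regular points are dense.

The proof does not pass through the finite-dimensional theorem. All of its estimates are independent of the codimension, and its blow-ups, which are taken modulo isometries, turn out to be finite-dimensional.
\end{abstract}
\maketitle

\section{Introduction}

When Douglas \cite{Douglas} and Rad\'o \cite{Rado} solved Plateau's problem around 1930, a solution meant a conformal harmonic map defined on a disc. Thirty years later, Federer and Fleming \cite{FF} removed the restriction on the topological type by minimizing mass among integral currents. The price was that their solutions were a priori only rectifiable sets with multiplicity, and it became a basic question whether they are surfaces in the older sense. Fleming \cite{Fleming} showed that in $\R^3$ they are smooth away from the boundary. In higher codimension this cannot be true, since complex curves minimize mass and may have crossings and branch points. The first general bound on the singularities is due to Almgren:

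\begin{theorem}[\cite{Almgren}; see also \cite{DS1}]\label{theoremalmgren}
The interior singular set of an $m$-dimensional mass-minimizing integral current in $\R^N$ has Hausdorff dimension at most $m-2$.
\end{theorem}

For $m=2$ this still allows a Cantor set of singularities. White \cite{White} proved that two-dimensional minimizers have unique tangent cones, and the original question was then answered by Chang. A complete proof, including the construction of the ``branched center manifold'' on which Chang's argument rests, was given by De Lellis, Spadaro, and Spolaor.

\begin{theorem}[\cite{Chang,DSS}; generalized by Theorem \ref{theoremmain} below]\label{theoremchang}
Near each interior point, a two-dimensional mass-minimizing integral current in $\R^N$ is a finite sum of branched minimal discs, and its interior singularities are isolated.
\end{theorem}

The Euclidean theory has continued to develop. See for example \cite{KW} for the structure of branch points, and \cite{OpenAI} for a bound on the singular set of stationary integral varifolds.

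Meanwhile, Ambrosio and Kirchheim \cite{AK} extended the theory of currents to metric spaces and solved Plateau's problem in infinite-dimensional Hilbert space. Minimizers of infinite codimension also arise in geometry, notably in Song's spherical Plateau problem \cite{Song}. The strongest published result on their regularity that we know of is the following:

\begin{theorem}[\cite{ADS}]\label{theoremADS}
A mass-minimizing integral current in a Hilbert space is regular on a dense open subset of its interior support.
\end{theorem}

This does not exclude a singular set of positive area. Parts of Almgren's linear theory have been carried over to Hilbert space in \cite{BDG,BDW}. However, the proofs of Theorems \ref{theoremalmgren} and \ref{theoremchang} use compactness arguments and constants which depend on $N$. Nor can these theorems be applied to finite-dimensional projections, because a projection of a minimizer need not minimize.

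In this paper we prove that Theorem \ref{theoremchang} holds in every Hilbert space. The outline of the proof is Chang's: we follow the average of the sheets of the current by a branched surface, use a frequency function to show that the sheets separate from it, and induct on the multiplicity. The Lipschitz approximation and the role of higher integrability come from \cite{Almgren,DS1}. From Brena, De Lellis, and Franceschini \cite{BDF} we take the idea of approximating at every scale by exact minimal surfaces rather than by planes, and of working with the distance to them. We fit these surfaces to the barycenter of the current with a quadratic error. This lets us stop the approximation at an arbitrarily high power of the scale, so that the nonlinear errors in the frequency are controlled by the height alone. Compactness is recovered by applying isometries, and a conservation law for one Fourier mode then shows that the sheets separate in the same way at all small scales.

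\section{Statement of results}

\begin{convention}
The letter $\HH$ denotes a real Hilbert space, and currents are understood in the sense of \cite{AK}. We write $\MM(T)$ for the mass of $T$ and $\|T\|$ for its mass measure. Balls in $\HH$ are denoted $\BB(z,r)$ and planar discs $B(x,r)$, or $\BB_r$ and $B_r$ if centered at the origin. The disc $sB$ is concentric with $B$ and $s$ times as large.
\end{convention}

\begin{convention}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$. The constant $C$ may depend on the fixed data of the statement being proven, such as multiplicities and density bounds, but not on the scale or on the dimension of any subspace of $\HH$.
\end{convention}

An integral current $T$ is \emph{minimizing} in an open set $\Omega\subset\HH$ if $\spt\partial T\cap\Omega=\emptyset$ and $\MM(T)\leq\MM(T+Z)$ for every integral cycle $Z$ supported in a closed ball contained in $\Omega$. A point of $\spt T\cap\Omega$ is \emph{regular} if near it $T$ is an integer multiple of a smooth embedded submanifold, and \emph{singular} otherwise.

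\begin{theorem}\label{theoremmain}
Let $T$ be a two-dimensional integral current in $\HH$ which is minimizing in $\Omega$, and let $z\in\spt T\cap\Omega$. Then there are positive integers $\theta_1,\dots,\theta_n$ and injective conformal harmonic maps $\phi_1,\dots,\phi_n:B_1\to\HH$ with $\phi_j(0)=z$ such that
\[
T=\sum_{j=1}^n\theta_j\,(\phi_j)_\#\cur{B_1}\quad\text{in a neighborhood of }z.
\]
Each $\phi_j$ embeds $B_1\setminus\{0\}$, and the images of different maps meet only at $z$. In particular, the singular set of $T$ is discrete in $\Omega$.
\end{theorem}

Filling in the punctures of the regular part, and repeating each component according to its multiplicity, gives a global version:

\begin{corollary}
The restriction of $T$ to $\Omega$ is the image of a Riemann surface, not necessarily connected, under a conformal harmonic map.
\end{corollary}

\begin{remark*}
The conclusion cannot be improved. For example, the holomorphic disc $\zeta\mapsto(2^{-j}\zeta^j)_{j\geq2}$ in complex $\ell^2$ is calibrated by the K\"ahler form and has a branch point. No open piece of it lies in a finite-dimensional subspace.
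\end{remark*}

\begin{remark*}
We treat only the interior regularity of two-dimensional currents in a flat Hilbert space. The one substantial result that we import from the finite-dimensional regularity theory concerns the linear problem (Fact \ref{factdir}).
\end{remark*}

\section{A general decomposition theorem}

We now state a theorem about currents lying over a covering of the punctured disc, and deduce Theorem \ref{theoremmain} from it. Supports are separable and orthogonal projections do not increase mass, so we may assume that $\HH$ is separable and infinite-dimensional.

We use freely the slicing and closure theorems of \cite[\S\S5,8]{AK} and the representation of a rectifiable current by a multiplicity and a unit orienting $2$-vector \cite[\S9]{AK}. Let $\Pi$ denote the orthogonal projection onto the approximate tangent plane. The proofs of the next statements in \cite[\S\S16--17]{Simon} do not involve the ambient dimension.

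\begin{fact}\label{factmono}
If $T$ is minimizing, then $\int\tr(\Pi\,DX)\,d\|T\|=0$ for every Lipschitz $C^1$ vector field $X$ supported in a smaller ball. If $0\in\spt T$, then $\Theta(r)=\|T\|(\BB_r)/\pi r^2\geq1$ satisfies
\[
\Theta(r)-\Theta(s)=\frac1\pi\int_{\BB_r\setminus\BB_s}\frac{|\Pi^\perp z|^2}{|z|^4}\,d\|T\|.
\]
Moreover, $\psi(0)\leq(\pi r^2)^{-1}\int_{\BB_r}\psi\,d\|T\|$ for every $C^2$ function $\psi\geq0$ with $\tr(\Pi D^2\psi)\geq0$.
\end{fact}

\begin{fact}[\cite{BDP}]\label{factloops}
An integral $1$-cycle $Z$ is a countable sum of closed Lipschitz curves whose lengths add up to $\MM(Z)$. Coning off each curve, we see that $Z$ bounds a current of mass $\lesssim\MM(Z)^2$ in the closed convex hull of its support.
\end{fact}

\begin{fact}[Cf. \cite{Li}]\label{factfinite}
A vector space of functions on a finite measure space, all of which satisfy $\sup|\psi|\leq C\|\psi\|_{L^2}$, is finite-dimensional.
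\end{fact}

Indeed, an orthonormal family satisfies $\sum\psi_i^2\leq C^2$ pointwise, and we may integrate.

Write $\HH=\R^2\oplus Y$ and $z=(x,y)$. Let $\Sigma_q$ be the connected $q$-fold covering of $\R^2\setminus\{0\}$, with the flat metric. The distance from $x\in\Sigma_q$ to the missing \emph{vertex} is denoted $|x|$, and $\Sigma_q(r)=\{|x|<r\}$.

\begin{definition}
Let $U$ be open in $\R^2$ or in $\Sigma_q$, and let $Q\geq1$. A \emph{$Q$-sheet over $U$} is a locally integral $2$-current $S$ in $U\times Y$ such that, for some $C_0$ and every embedded disc $B\Subset U$:
\begin{itemize}
\item[(i)] in $B\times Y$, the current $S$ has bounded support and no boundary, and it projects to $Q\cur B$;
\item[(ii)] its mass cannot be decreased by adding an integral cycle with bounded support lying over a compact subset of $B$;
\item[(iii)] $\|S\|(\BB(z,r)\cap(B\times Y))\leq C_0r^2$ for all $z$ and $r$.
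\end{itemize}
The \emph{height} of $S$ relative to $u:B\to Y$ is the supremum of $|y-u(x)|$ on $\spt S\cap(B\times Y)$.
\end{definition}

Note that (ii) and (iii) pass to the restriction of $S$ to a relatively open and closed part of its support.

\begin{theorem}\label{theoremgeneral}
Let $S$ be a $Q$-sheet over $\Sigma_q(r_0)$, and suppose that $|y|\leq|x|^{1+2\gamma}$ on $\spt S$ for some $\gamma>0$. Then there are a multiple $q'$ of $q$ and a radius $r>0$ such that the lift of $S$ to $\Sigma_{q'}(r)$ is a finite sum of positive multiples of pairwise disjoint smooth minimal graphs, whose slopes tend to zero at the vertex.
\end{theorem}

To apply this we need White's theorem in Hilbert space. As in \cite{Reifenberg,White}, we compare the current with a harmonic extension.

\begin{lemma}\label{lemmacone}
Let $T$ be minimizing near $0\in\spt T$. As $r\to0$, the currents $T_r=(z\mapsto z/r)_\#T$ converge to a finite sum $C=\sum Q_j\cur{P_j}$ of planes meeting only at $0$. For some $\kappa>0$ we have $\dist(z,\spt C)\lesssim|z|^{1+\kappa}$ for $z\in\spt T$ near $0$.
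\end{lemma}
\begin{proof}
Parametrize a loop of length $2\pi\lambda$ in the unit sphere by $[0,2\pi]$ with constant speed, and let $a_n$ be the mean square of its component of frequency $n\geq0$. Then $\sum a_n=1$ and $\sum n^2a_n=\lambda^2$. Its harmonic extension has area at most $\pi\sum na_n$. Let $k=\lfloor\lambda\rfloor$. Since $(n-k)(n-k-1)\geq0$ for all integers $n$,
\[
\sum na_n\leq\frac{\lambda^2+k(k+1)}{2k+1}=\lambda-\frac{(\lambda-k)(k+1-\lambda)}{2k+1}\leq\lambda-\frac{\dist(\lambda,\mathbb Z)}{4\lambda+2}.
\]
The extension can be made Lipschitz at an arbitrarily small cost in area, by interpolating linearly near the boundary.

For a.e.\ $r$, let $2\pi r\Lambda$ be the mass of the slice of $T$ by $\partial\BB_r$, so that $\Lambda\leq\Theta+r\Theta'/2$. Fact \ref{factloops} and minimality give $\Theta\leq\Lambda-\dist(\Lambda,\mathbb Z)/(4\Lambda+2)$. These two inequalities imply $\dist(\Theta,\mathbb Z)\lesssim r\Theta'$. Hence $\Theta(0+)$ is an integer, and $\Theta(r)-\Theta(0+)\lesssim r^{6\kappa}$ for some $\kappa>0$.

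Fix $R\geq4$. For $r/2\leq s\leq r$, the homotopy by dilations shows that in $\BB_R$ the difference $T_r-T_s$ bounds a current of mass $\lesssim\int_{\BB_R}|\Pi^\perp z|\,d\|T_r\|$. By Fact \ref{factmono} this is $\lesssim r^{3\kappa}$. Summing over dyadic scales, we find that $T_r$ converges to a locally integral cone $C$, with
\[
T_r-C=\partial W_r\ \text{ in }\BB_R,\qquad\MM(W_r)\lesssim r^{3\kappa}.
\]
Slices of $W_r$ turn competitors for $C$ into competitors for $T_r$, so $C$ is minimizing. If $\psi$ is a linear functional, then Fact \ref{factmono} applied to $\psi^2$, together with homogeneity, bounds $\psi^2$ on $\spt C\cap\BB_1$ by a multiple of $\int_{\BB_1}\psi^2\,d\|C\|$. By Fact \ref{factfinite}, $C$ lies in a finite-dimensional subspace. There, two-dimensional minimizing cones are known to be sums of planes meeting only at the origin \cite{Morgan,White}.

Finally, let $z\in\spt T_r\cap\BB_2$ and $s=\dist(z,\spt C)>0$. Some sphere about $z$ with radius in $(s/2,s)$ cuts $W_r$ in a current of mass $\lesssim r^{3\kappa}/s$. Up to sign, this slice has the same boundary as the part of $T_r$ inside the sphere. Thus $s^2\lesssim r^{3\kappa}/s$.
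\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremmain} assuming Theorem \ref{theoremgeneral}]
Take $z=0$. By Lemma \ref{lemmacone}, near $0$ the set $\spt T\setminus\{0\}$ splits into disjoint pieces, one tangent to each $P_j$. The $j$th piece is a $Q_j$-sheet over a punctured disc in $P_j$; to check (ii), retract competitors onto a small ball in the $Y$ variable. By Theorem \ref{theoremgeneral}, after shrinking the disc its support is a smooth embedded minimal surface, which covers the punctured disc finitely many times with bounded distortion. Each component is therefore quasiconformally, and hence conformally, a punctured disc. Its conformal parametrization is bounded and harmonic, so it extends over the puncture.
\end{proof}

Section \ref{sectionlocal} collects the local estimates that we need, and Section \ref{sectionproof} proves Theorem \ref{theoremgeneral}. Two technical lemmas are proven in Section \ref{sectiontechnical}.

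\section{Sheets close to a smooth surface}\label{sectionlocal}

\subsection{First variation and frequency}
Let $M$ be a smooth graph with small slope, second fundamental form $A$, and mean curvature $\mc=\tr A$. Let $S$ be a sheet in a thin tubular neighborhood of $M$, with nearest point projection $\pp$. Quantities defined on $M$ are always evaluated at $\pp(z)$. For $\|S\|$-a.e.\ $z$ put
\[
v=z-\pp(z),\qquad t=|\vec S-\vec M|,\qquad n(\xi)=-\Pi^\perp\xi\quad(\xi\in TM),
\]
where arrows denote orienting $2$-vectors. Since $\langle\vec S,\vec M\rangle^2=\det(I-n^*n)$, we have $|n|\lesssim t$ and $t^2=|n|^2+O(t^4)$.

The pair $(v,n)$ plays the role of a function and its derivative. Indeed, if $M=\gr u$ with $|Du|+|D^2u|\lesssim\delta$, then on the graph of $u+f$ with $|Df|\lesssim\lambda$ we have
\begin{equation}\label{firstorder}
|v-f|\lesssim\delta|f|,\qquad|n-Df|+\big|t-|Df|\big|\lesssim(\delta+\lambda)|Df|+\delta|f|.
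\end{equation}

\begin{lemma}\label{lemmavariation}
Let $\rho>0$ and $\delta\leq1$ be functions on $M$ such that $\rho|A|+\rho^2|\nabla A|\lesssim\delta$ and $|v|/\rho$ is small. Put
\[
\err=t^3+(|v|/\rho)^3+|v|\,(|\mc|+\rho|\nabla\mc|),\qquad\err'=\err+\delta|v|^2/\rho^2.
\]
For compactly supported $C^1$ functions $\varphi$ and tangent fields $\xi$ on $M$, with all integrals taken against $\|S\|$,
\begin{align}
\label{outer}\Big|\int\varphi|n|^2+v\cdot n(\nabla\varphi)\Big|&\lesssim\int|\varphi|\err'+\rho|\nabla\varphi|\err,\\
\label{gradient}\Big|\int|v|^2\Div\xi+2v\cdot n(\xi)\Big|&\lesssim\int\rho\,(|\xi|+\rho|\nabla\xi|)\,\err,\\
\label{inner}\Big|\int\tfrac12|n|^2\Div\xi-n^*n:\nabla\xi\Big|&\lesssim\int\Big(\frac{|\xi|}\rho+|\nabla\xi|\Big)\err'+\delta|n|^2\frac{|\xi|}\rho.
\end{align}
\end{lemma}
\begin{proof}
Let $P$ be the projection onto $TM$, let $A_v$ be the shape operator in the direction $v$, and let $R=(I-A_v)^{-1}$. Then
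\[
D\pp=RP,\qquad Dv=P^\perp-A_vRP,\qquad P\Pi P=I-n^*n\ \text{ on }TM,
\]
and $v\cdot\Pi\xi=v\cdot n(\xi)$. In particular,
\begin{equation}\label{divv}
\tr(\Pi Dv)=|n|^2-\mc\cdot v+O(|A||v||n|^2+|A|^2|v|^2).
\end{equation}
We apply Fact \ref{factmono} to three vector fields and use Young's inequality on the errors. The field $\varphi v$ gives \eqref{outer}; apart from those in \eqref{divv}, the only error is $O(|\nabla\varphi||A||v|^2t)$. The field $|v|^2\xi$ gives \eqref{gradient}, with error $O(|v|^2(t^2+|A||v|)|\nabla\xi|+|A||v|^2t|\xi|)$.

The third field is $X=(I-A_v)\xi$. Its derivative in the direction $\dot z$, with $\dot x=RP\dot z$, is
\[
(I-A_v)\nabla_{\dot x}\xi-(\nabla_{\dot x}A)_v\xi-A_{P^\perp\dot z}\,\xi+A(\dot x,X).
\]
Take the trace against $\Pi$. The first term gives $\Div\xi-n^*n:\nabla\xi+O(|A||v|t^2|\nabla\xi|)$. By the Codazzi equation, the second gives $-v\cdot\nabla_\xi\mc+O(|\nabla A||v|(t^2+|A||v|)|\xi|)$. The last two cancel up to $O(|A|^2|v||n||\xi|)$.

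On the other hand, the form $\pp^*(\Div\xi\,\mathrm{vol}_M)$ is exact, so $\int J\Div\xi\,d\|S\|=0$, where
\begin{equation}\label{jacobian}
J=\langle\vec S,\vec M\rangle\det R=1-t^2/2+O(|\mc||v|+|A|^2|v|^2).
\end{equation}
Subtracting this identity gives \eqref{inner}.
\end{proof}

Our frequency function is a weighted version of Almgren's, in the manner of \cite{GL,Kukavica}. Suppose that $M$ is the graph of $u$ over $\Sigma_q(r_0)$ and that $\rho=|x|$ on $M$. Suppose also that $\rho^{j-1}|D^ju|\lesssim\delta(\rho)$ for $1\leq j\leq3$, where $\delta$ is small and nondecreasing. Put
\[
m=|\nabla\rho|^2,\qquad\xi_0=\rho\nabla\rho/m,\qquad w=(1-\rho^2/r^2)_+,
\]
and define functions of $r$ by
\begin{gather*}
H=r^{-2}\!\int m|v|^2w^2,\qquad F=r^{-2}\!\int m\,v\cdot n(\xi_0)\,w^2,\qquad G=r^{-2}\!\int m|n(\xi_0)|^2w^2,\\
D=\int|n|^2w^3,\qquad E=\int\err w+\delta\rho^{-2}|v|^2w^2,\qquad I=\frac D{6H}.
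\end{gather*}
By the Cauchy--Schwarz inequality, $F^2\leq GH$.

\begin{lemma}\label{lemmafrequency}
We have
\begin{equation}\label{three}
D=6F+O(E),\qquad rH'=2F+O(E),\qquad rD'=12G+O(E+\delta(r)D).
\end{equation}
Consequently, if $H>0$ and $\kappa:=\delta(r)+E/H\lesssim1$, then
\begin{equation}\label{frequency}
\frac{rH'}H=2I+O(\kappa),\qquad rI'=2\,\frac{GH-F^2}{H^2}+O(\kappa(1+I)).
\end{equation}
\end{lemma}
\begin{proof}
We have $\nabla\xi_0=\mathrm{Id}+O(\delta)$ and $\rho|\nabla m|\lesssim\delta$, while the identities $\nabla w=-2m\xi_0/r^2$ and $\xi_0\cdot\nabla w=-r\,\partial_rw$ hold exactly where $w>0$. Insert $w^3$, $r^{-2}mw^2\xi_0$, and $w^3\xi_0$ into \eqref{outer}, \eqref{gradient}, and \eqref{inner} respectively. This gives \eqref{three}. Cutting off at the vertex costs nothing in the limit, since the mass over $\Sigma_q(\epsilon)$ is $O(\epsilon^2)$. Then \eqref{frequency} follows by differentiating $D/6H$.
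\end{proof}

\subsection{Minimal graphs}
Write the minimal surface system as $\Div\mathcal F(Du)=0$, where $\mathcal F(P)=P+O(|P|^3)$ is the gradient of $\sqrt{\det(I+P^*P)}$. Equivalently, $g^{ij}D_{ij}u=0$ with $g=I+Du^*Du$. A solution is \emph{admissible} if it is smooth, takes values in a finite-dimensional subspace of $Y$, and has slope $\sup|Du|\leq\delta_0$, where $\delta_0$ is a small constant.

\begin{lemma}\label{lemmaelliptic}
\begin{itemize}
\item[(a)] If $u,u'$ are admissible on $B_1$, then on each smaller disc $\|Du\|_{C^4}\lesssim\sup|Du|$ and $\|u-u'\|_{C^4}\lesssim\|u-u'\|_{L^1(B_1)}$.
\item[(b)] If $u:\overline{B_1}\to Y$ has finite-dimensional range and $\|Du\|_{C^1}$ is small enough, then there is an admissible $u^*$ with $\|u-u^*\|_{C^1}\lesssim\sup|\Div\mathcal F(Du)|$.
\end{itemize}
\end{lemma}
\begin{proof}
These statements are classical, and the point is that the constants do not depend on the range. A H\"older seminorm of a $Y$-valued function is the supremum of those of its components $\langle\,\cdot\,,y\rangle$, $|y|=1$. So H\"older estimates for scalar equations hold for $Y$-valued functions, and by absorption they hold for systems whose coefficients are H\"older close to those of $\Delta$.

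For (a), apply the Cordes--Nirenberg and Schauder estimates to $g^{ij}D_{ij}u=0$, and then to the difference of the equations for $u$ and $u'$. For (b), solve
\[
\Delta\psi=-\Div\mathcal F(Du)-\Div\big[\mathcal F(Du+D\psi)-\mathcal F(Du)-D\psi\big]
\]
with zero boundary values by contraction in $C^{1,1/2}$, and let $u^*=u+\psi$.
\end{proof}

Through Lemma \ref{lemmagehring} we work in the following setting:
\begin{equation}\label{setting}
\begin{gathered}
\text{$S$ is a $Q$-sheet over $B_1$, $u$ is admissible with slope $\leq\delta$,}\\
\text{and the height of $S$ relative to $u$ is at most $b$,}
\end{gathered}
\end{equation}
where $\delta,b>0$ are small enough. We take $M=\gr u$ and define a measure on $B_{7/8}$ by $\mu(U)=\int_{U\times Y}t^2\,d\|S\|$.

The form $\omega=\pp^*\mathrm{vol}_M$ vanishes on cycles. So $S$ also minimizes the \emph{excess} $\MM(R)-R(\omega)$, which by \eqref{jacobian} equals
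\begin{equation}\label{excess}
\int\big(t^2/2+O(\delta^2|v|^2)\big)\,d\|R\|.
\end{equation}

The shear $(x,y)\mapsto(x,y-u(x))$ sends $\vec S$ to
\[
\zeta_0\,e_1\wedge e_2+\zeta_1\wedge e_2+e_1\wedge\zeta_2+(\text{an element of }\Lambda^2Y),
\]
where $\zeta_0\in\R$, $\zeta_i\in Y$, and $|\zeta_i|\lesssim t+b$. Since $\partial S=0$, every test function $\Psi$ satisfies
\begin{equation}\label{noboundary}
\int(\zeta_0\,\partial_i\Psi+\zeta_i\cdot D_y\Psi)(x,y-u(x))\,d\|S\|=0\qquad(i=1,2).
\end{equation}
Also, $\int_{U\times Y}\zeta_0\,d\|S\|=Q|U|$ and $\zeta_0\geq1/2-Ct^2$, so
\begin{equation}\label{mass}
\|S\|(U\times Y)\lesssim|U|+\mu(U).
\end{equation}
For a.e.\ $x$, the slice $S_x$ is a signed sum of points of $Y$ with total weight $Q$. Its \emph{barycenter} $a(x)$ is their signed sum divided by $Q$. It does not depend on $u$.

\begin{lemma}[Cf. \cite{BDF}]\label{lemmaheight}
The height of $S$ relative to $u$ over $B_{1/2}$ is $\lesssim\int_{B_1\times Y}|y-u(x)|\,d\|S\|$. Moreover, $\mu(B_{3/4})\lesssim b^2$.
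\end{lemma}
\begin{proof}
The gradient of $|v|^2$ is $2v$, so \eqref{divv} gives $\tr(\Pi D^2|v|^2)\geq-C\delta^2|v|^2$. Suppose that $|v|\leq V$ on $\spt S\cap\BB(z,s)$. Applying Fact \ref{factmono} to $|v|^2+C\delta^2V^2|\cdot-z|^2$ yields
\[
|v(z)|^2\lesssim s^{-2}V\int|v|\,d\|S\|+\delta^2V^2.
\]
Choose $z\in\spt S$ over $B_{7/8}$ maximizing $(7/8-|x|)^2|v|$ up to a factor of $2$, and let $s=(7/8-|x|)/2$. We may take $V=8|v(z)|$, and the first assertion follows.

Now let $3/4\leq r<r'\leq7/8$, and let $\chi$ vanish on $B_r$ and equal $1$ outside $B_{r'}$. Compare $S$ with its image under $(x,y)\mapsto(x,u+\chi\cdot(y-u))$. Over $B_r$ the image is $Q\cur M$, which has no excess. If $r'-r\geq b$, then over the annulus the image of $\vec S$ is $\vec M+O(t+b/(r'-r))$. Every $2$-vector $\zeta$ satisfies $|\zeta|-\langle\zeta,\vec M\rangle\lesssim|\zeta-\vec M|^2$, so
\[
\mu(B_r)\leq C\mu(B_{r'}\setminus B_r)+Cb^2/(r'-r)^2.
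\]
This is trivial if $r'-r<b$. Add $C\mu(B_r)$ to both sides and iterate \cite[Lemma 6.1]{Giusti}.
\end{proof}

\begin{lemma}\label{lemmafit}
Let $L\varphi=\Div(D\mathcal F(Du)D\varphi)$. For $\varphi\in C_c^\infty(B_{3/4},Y)$,
\begin{equation}\label{barycenter}
\Big|\int(a-u)\cdot L\varphi\,dx\Big|\lesssim b^2\sup|D\varphi|.
\end{equation}
There is an admissible $u'$ on $B_{1/2}$ with $\|u'-u\|_{C^1}\lesssim b$ and $\|a-u'\|_{L^1(B_{1/2})}\lesssim b^2$.
\end{lemma}
\begin{proof}
Let $X=(0,\varphi(x))$. Where $t$ is small, the tangent plane of $S$ is the graph of $Du+(\zeta_1,\zeta_2)/\zeta_0$, and Taylor expansion gives
\[
\tr(\Pi DX)=\zeta_0\mathcal F(Du):D\varphi+D\mathcal F(Du)[\zeta_1,\zeta_2]:D\varphi+O((t+b)^2|D\varphi|).
\]
Where $t$ is not small this is trivial. Now integrate. The left side gives $0$, and so does the first term on the right, because $u$ is minimal. By \eqref{noboundary}, the second term gives $-Q\int(a-u)\cdot L\varphi$. Thus \eqref{barycenter} follows from Lemma \ref{lemmaheight}.

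Choose a finite-dimensional subspace $Y_0$ containing the range of $u$, so large that the projection $\psi$ of $a-u$ to $Y_0$ is within $b^2$ of $a-u$ in $L^1$. The operator $L$ preserves $Y_0$-valued functions. As in Lemma \ref{lemmaelliptic}, $\sup|D\varphi|\lesssim\|L\varphi\|_{L^4}$. So by \eqref{barycenter} and the Hahn--Banach theorem there is $\psi_1$ with $\|\psi_1\|_{L^{4/3}}\lesssim b^2$ and $L(\psi-\psi_1)=0$ in $B_{3/4}$. The function $\psi_2=\psi-\psi_1$ is then smooth, and $\|\psi_2\|_{C^2(B_{1/2})}\lesssim\|\psi_2\|_{L^1}\lesssim b$. Hence $|\Div\mathcal F(Du+D\psi_2)|\lesssim b^2$, and we apply Lemma \ref{lemmaelliptic}(b) to $u+\psi_2$.
\end{proof}

\subsection{Multiple-valued approximation}
Let $\AQ(Y)$ be the space of unordered $Q$-tuples in $Y$, with the metric $\GG$ given by the optimal $\ell^2$ matching. For $f=\sum\cur{f_i}$ we write $|f|^2=\sum|f_i|^2$ and $|Df|^2=\sum|Df_i|^2$.

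A Lipschitz map from a subset of $\R^2$ to $\AQ(Y)$ extends to $\R^2$, with the Lipschitz constant multiplied by a factor depending only on $Q$ (\cite{Goblet}; cf. \cite[Theorem 1.7]{DS0}). Its graph is a locally integral current without boundary. This is proven in \cite{DS2} for finite-dimensional $Y$, and follows in general by letting finite-dimensional projections tend to the identity.

\begin{fact}[{\cite[Theorem 0.12]{DS0}}]\label{factdir}
Let $f$ be a Dirichlet-minimizing map from a planar domain to $\AQ(\R^N)$. Outside a discrete set, $f$ is locally a sum of $Q$ harmonic functions, any two of which are identical or nowhere equal.
\end{fact}

The next two lemmas are proven in Section \ref{sectiontechnical}.

\begin{lemma}\label{lemmacomparison}
Assume \eqref{setting}. Let $B$ be a disc of radius $r$ with $8B\subset B_{3/4}$. Let $e\geq b^2+r^{-2}\mu(8B)$, and let $\lambda\geq e^{1/8}$ be small enough. Put
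\[
K=\{x\in4B:\mu(B(x,s))\leq\lambda^2s^2\text{ for all }s\leq4r\}.
\]
\begin{itemize}
\item[(a)] There is $f:4B\to\AQ(Y)$ with $\Lip f\lesssim\lambda$, $|f_i|\leq b$, and $\int|Df|^2\lesssim er^2$, such that $S$ agrees with the graph of $u+f$ over $K$.
\item[(b)] Let $g:4B\to\AQ(Y)$ satisfy $|g_i|\leq b$ and $\Lip g+r^{-1}\sup\GG(f,g)\lesssim\lambda$. Let $1\leq s\leq2$, $\lambda\leq\eta\leq1/4$, and $W=(s+\eta)B\setminus(s-\eta)B$. Then
\begin{multline*}
\mu(sB)\leq(1+C\delta+C\lambda)\int_{sB}|Dg|^2+C(\delta b^2+\eta^{-2}e^{3/2})r^2\\
+C\int_W\Big(|Df|^2+|Dg|^2+\frac{\GG(f,g)^2}{\eta^2r^2}\Big).
\end{multline*}
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemmagehring}
There is $\alpha\in(0,1/2]$, depending only on $Q$ and $C_0$, such that \eqref{setting} implies $\int_{B_{1/2}\times Y}t^{2+\alpha}\,d\|S\|\lesssim b^{2+\alpha}$.
\end{lemma}

\begin{lemma}[Blow-up]\label{lemmablowup}
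Let $U$ be connected, let $S_k$ be $Q$-sheets over open sets exhausting $U$, let $u_k$ be $Y$-valued functions, and let $b_k\to0$. Suppose that every point of $U$ lies in a disc on which $S_k$ has height $O(b_k)$ relative to $u_k$, and on which $\|u_k-u_k^*\|_{C^1}=o(b_k)$ for admissible $u_k^*$ with slopes tending to $0$. Then after passing to a subsequence and applying linear isometries of $Y$, there is a continuous $f:U\to\AQ(Y)$ such that:
\begin{itemize}
\item[(a)] under $(x,y)\mapsto(x,(y-u_k(x))/b_k)$, the slices of $S_k$ converge to $f$ locally in measure, and the supports converge locally uniformly to the graph of $f$;
\item[(b)] $\sum_i\langle f_i,y_0\rangle^2$ is subharmonic for every $y_0\in Y$;
\item[(c)] if $f$ has finite-dimensional range, then it is locally Dirichlet-minimizing;
\item[(d)] if $f$ vanishes on a disc, then it vanishes identically.
\end{itemize}
The isometries may be chosen to fix a given finite-dimensional subspace.
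\end{lemma}
\begin{proof}
(a) On a small disc, let $f_k$ be given by Lemma \ref{lemmacomparison} for $u_k^*$, with $e=O(b_k^2)$ and $\lambda=b_k^{\alpha/4}$. By \eqref{mass}, for small $c$ the measure $\mu$ is bounded by a constant times the sum of $c^2\lambda^2\,dx$ and the part of $\mu$ coming from $\{t>c\lambda\}$. The maximal theorem and Lemma \ref{lemmagehring} therefore give
\begin{equation}\label{badset}
|4B\setminus K|+\|S_k\|((4B\setminus K)\times Y)\lesssim(b_k/\lambda)^{2+\alpha}=o(b_k^2).
\end{equation}
Together with \eqref{firstorder}, this bounds $Df_k/b_k$ in $L^{2+\alpha}$. By Morrey's inequality, applied to the distance from each point of $\AQ(Y)$, the maps $f_k/b_k$ are equicontinuous.

Cover $U$ by countably many such discs, and list the values of the maps $f_k/b_k$ at countable dense sets. By the Gram--Schmidt process, after an isometry depending on $k$ the first $j$ listed vectors lie in a fixed finite-dimensional space $Y_j$, for all $j\leq k$. (Begin the list with a basis of the subspace to be fixed.) A subsequence now converges uniformly on each disc, and the limits agree on overlaps by \eqref{badset}.

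Suppose that $z\in\spt S_k$ is at vertical distance at least $\epsilon b_k$ from the graph of $u_k^*+f_k$. By equicontinuity, $\BB(z,\epsilon b_k/4)$ misses this graph for large $k$. This ball carries mass $\gtrsim\epsilon^2b_k^2$, contradicting \eqref{badset}.

(b) Let $\psi=\langle y-u_k^*(x),y_0\rangle$. The quantity $\tr(\Pi D^2\psi)$ vanishes when $\Pi$ is tangent to the graph of $u_k^*$ over $x$, so in general it is $o(1)(t+b_k)$. For $\varphi(x)\geq0$, the first variation along $\varphi D(\psi^2)-\psi^2D\varphi$ then gives $\int\psi^2\Delta\varphi\,d\|S_k\|\geq-o(b_k^2)$. Divide by $b_k^2$ and pass to the limit.

(c) Project $f_k$ to the span of the range of $f$. Lower semicontinuity, \eqref{firstorder}, and \eqref{badset} give $\int_B|Df|^2\leq\liminf b_k^{-2}\mu(B)$. Let $g$ be a competitor equal to $f$ outside $B$, and approximate it in $L^2$ and in energy by Lipschitz maps $g'$ \cite{DS0}. Apply Lemma \ref{lemmacomparison}(b) to $b_kg'$ with $s=1$, replacing $b_k$ by a constant multiple if needed. Let $k\to\infty$, then $g'\to g$, and then $\eta\to0$. The integral over $W$ disappears, by the $L^{2+\alpha}$ bound, and we get $\int_B|Df|^2\leq\int_B|Dg|^2$.

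(d) Form the $3\times3$ Gram matrix of $v,n(e_1),n(e_2)$, multiply by $b_k^{-2}\|S_k\|$, and project to the plane. By Lemma \ref{lemmaheight}, a subsequence of these positive semidefinite matrix measures converges weakly. The first entry of the limit is $|f|^2dx$. By Lemma \ref{lemmagehring}, the limit satisfies the Euclidean versions of \eqref{outer}--\eqref{inner} with no errors. So \eqref{frequency} holds for it about every center, with $\kappa=0$. If $H(r)>0$, then $I$ stays bounded as $r$ decreases, and so $H$ stays positive. Hence if $f$ vanishes near a point, it vanishes on every disc about that point in which the limit was taken. Since $U$ is connected, $f\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{theoremgeneral}}\label{sectionproof}

We use induction on $Q$. It suffices to show that near the vertex, either $S$ is $Q$ times a smooth minimal graph whose slope tends to zero, or a finite lift of $S$ is a sum of at least two sheets with disjoint supports. The argument has five steps:
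\begin{itemize}
\item[Step 1:] Construct a smooth graph $M$ which follows the barycenter of $S$.
\item[Step 2:] Bound the errors in the first variation by the height of $S$ relative to $M$.
\item[Step 3:] Show that the frequency has a finite limit at the vertex.
\item[Step 4:] Show that every blow-up at the vertex has at least two disjoint sheets.
\item[Step 5:] Show that the sheets of one blow-up persist at all smaller scales.
\end{itemize}
We decrease $r_0$ whenever convenient.

\medskip
{\bf Step 1: The center manifold.}
Fix an integer $d\geq4/\alpha$. For $0<\ell\leq|x|/4$, let $\ell\,\beta(x,\ell)$ be the infimum of the heights of $S$ relative to admissible functions on $B(x,\ell)$. Call this disc \emph{bad} if
\[
\beta(x,\ell)>\tau(x,\ell):=|x|^\gamma(\ell/|x|)^d,
\]
and \emph{good} otherwise. The zero function shows that $\ell\beta\lesssim|x|^{1+2\gamma}$. So for small $r_0$, every bad disc has $\ell\leq10^{-4}|x|$.

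Suppose that $B(x,\ell')$ is good whenever $\ell\leq\ell'\leq|x|/4$. At each dyadic scale choose an admissible function with height at most $2\tau\ell'$. The support of $S$ meets every fiber, so consecutive functions differ by $O(\tau\ell')$. By Lemma \ref{lemmaelliptic}(a) and a telescoping sum, the function at scale $\ell$ satisfies
\begin{equation}\label{derivatives}
|D^ju|\lesssim|x|^{\gamma+1-j}\qquad(1\leq j\leq4)
\end{equation}
on $B(x,\ell/2)$.

Let $\sigma_0$ be a positive increasing $1$-Lipschitz function with $\sigma_0(r)\leq r/1000$, to be chosen below. Put
\[
\sigma(x)=\max\Big(\sigma_0(|x|),\ \sup_{B(x',\ell)\text{ bad}}\big(\ell-\dist(x,x')\big)\Big).
\]
This function is $1$-Lipschitz, and $B(x,\ell)$ is good whenever $\ell>\sigma(x)$. Take a partition of unity $(\chi_i)$ subordinate to discs $B_i=B(x_i,\sigma_i/10)$ of bounded overlap, where $\sigma_i=\sigma(x_i)$ and $|D^j\chi_i|\lesssim\sigma_i^{-j}$. Write $\tau_i=\tau(x_i,\sigma_i)$.

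Since $B(x_i,4\sigma_i)$ is good, Lemma \ref{lemmafit} provides an admissible $u_i$ on $B(x_i,\sigma_i)$ such that the height of $S$ relative to $u_i$ is $\lesssim\tau_i\sigma_i$, and the mean of $|a-u_i|$ is $\lesssim\tau_i^2\sigma_i$. Let
\[
u=\sum\chi_iu_i,\qquad M=\gr u.
\]
Neighboring functions $u_i$ approximate the same barycenter, so Lemma \ref{lemmaelliptic}(a) gives $|D^j(u-u_i)|\lesssim\tau_i^2\sigma_i^{1-j}$ on $B_i$ for $0\leq j\leq4$. Hence $u$ satisfies \eqref{derivatives} everywhere, and over $B_i$ we have
\begin{equation}\label{whitney}
|v|\lesssim\tau_i\sigma_i,\qquad|\mc|+\sigma_i|\nabla\mc|\lesssim\tau_i^2/\sigma_i,\qquad\int_{B_i}|a-u|\lesssim\tau_i^2\sigma_i^3.
\end{equation}

Suppose first that there are no bad discs near the vertex. Take $\sigma_0(r)=\epsilon r$ and let $\epsilon\to0$. By \eqref{derivatives} and \eqref{whitney}, the functions $u$ converge locally in $C^3$ to a function whose graph contains $\spt S$. By the constancy theorem, $S$ is $Q$ times this graph. The graph is minimal, hence smooth, and we are done.

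From now on we assume that bad discs accumulate at the vertex.

\medskip
{\bf Step 2: The errors are controlled by the height.}
Call a bad disc \emph{maximal} if all concentric discs of at least twice its radius are good. Every bad disc lies in a concentric maximal one. We write $J=B(x_J,\ell_J)$ and $\tau_J=\tau(x_J,\ell_J)$.

\begin{claim}\label{claimlower}
Let $J$ be a maximal bad disc close enough to the vertex, and let $B'\subset50J$ be a disc of radius $\ell_J$. Then for every Borel function $g$,
\[
\int_{B'\times Y}|y-g(x)|^2\,d\|S\|\gtrsim\tau_J^2\ell_J^4.
\]
\end{claim}
\begin{proof}
Otherwise there is a sequence $J_k$ tending to the vertex along which the ratio of the two sides tends to zero. Rescale $200J_k$ to $B_1$. Since $400J_k$ is good, \eqref{setting} holds with $b_k=C\tau_{J_k}$ and with slopes tending to zero. Let $u_k'$ be given by Lemma \ref{lemmafit}, and blow up relative to $u_k'$ on $B_{1/2}$.

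By assumption $\int_{B'\times Y}|y-g|\,d\|S\|=o(b_k)$. So $a-g$, and hence also $u_k'-g$, is $o(b_k)$ in $L^1(B')$. Thus the blow-up vanishes on a disc, and by Lemma \ref{lemmablowup}(d) it vanishes identically. By Lemma \ref{lemmablowup}(a), the height relative to $u_k'$ over $J_k$ is $o(b_k)$. This contradicts the badness of $J_k$.
\end{proof}

In particular, $h(r):=\inf_g\int_{\Sigma_q(r)\times Y}|y-g(x)|^2\,d\|S\|$ is positive for all $r$. We now fix
\[
\sigma_0(r)=10^{-3}\int_0^r\min(1,h(s/8))\,ds,
\]
and use the notation of Lemma \ref{lemmafrequency} with $\delta(\rho)=\rho^\gamma$. Note that $H(r)\gtrsim h(r/2)>0$.

\begin{claim}\label{claimerror}
Let $\gamma'=\alpha\gamma$ and $H^*(r)=\sup_{s\leq r}H(s)$. Then $E(r)\lesssim r^{\gamma'}H^*(r)$.
\end{claim}
\begin{proof}
Over $B_i$, the tilts relative to $M$ and to the graph of $u_i$ differ by $O(\tau_i)$. So Lemma \ref{lemmagehring} and \eqref{whitney} give
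\begin{equation}\label{localerror}
\int_{B_i\times Y}\err\,d\|S\|\lesssim\sigma_i^2\Big(\tau_i^{2+\alpha}+\tau_i^3\frac{|x_i|}{\sigma_i}\Big)\lesssim|x_i|^{\gamma'}\sigma_i^2\tau_i^2\Big(\frac{\sigma_i}{|x_i|}\Big)^3.
\end{equation}
This is where we need $d$ to be large. The discs with $\sigma_i=\sigma_0(|x_i|)$ contribute $\lesssim r^{\gamma'}h(r/4)\lesssim r^{\gamma'}H(r)$ to $\int\err w$.

By Vitali's lemma, there is a disjoint family of maximal bad discs such that every bad disc lies in $5J$ for some member $J$ of at least half its radius. Each remaining index $i$ can be assigned to a member $J$ with $x_i\in5J$ and $\sigma_i\leq4\ell_J$. Discard the members to which no index is assigned, so that $\sigma\lesssim\ell_J$ on $50J$. The discs assigned to $J$ lie in $6J$, and by \eqref{localerror} they contribute at most a constant times
\begin{equation}\label{charge}
|x_J|^{\gamma'-2}\,\tau_J^2\ell_J^4\cdot\frac{\ell_J}{|x_J|}\sup_{7J}w.
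\end{equation}

We need only consider $|x_J|<r+7\ell_J$. If $|x_J|\leq r-10\ell_J$, let $B_J'=J$. Otherwise, let $B_J'$ be the radial translate of $J$ centered at distance $r-10\ell_J$ from the vertex. Translates which overlap have comparable radii and come from nearby disjoint discs, so the discs $B_J'$ have bounded overlap. Over $B_J'$, both $\ell_J/|x_J|$ and $\sup_{7J}w$ are $\lesssim w$. Here we use that $\pp$ moves points by $o(\ell_J)$. By Claim \ref{claimlower} with $g=u$, the quantity \eqref{charge} is $\lesssim\int_{B_J'\times Y}\rho^{\gamma'-2}|v|^2w^2\,d\|S\|$. Summing over $J$,
\[
E(r)\lesssim r^{\gamma'}H(r)+\int\rho^{\gamma'-2}|v|^2w^2\,d\|S\|.
\]
Splitting the last integral into dyadic annuli proves the claim.
\end{proof}

{\bf Step 3: The limit of the frequency.}
By \eqref{three} and Claim \ref{claimerror}, $rH'\geq-Cr^{\gamma'}H^*$. Integrating gives $H^*(r)\leq H(r)+Cr^{\gamma'}H^*(r)$, so $H^*\leq2H$ for small $r$. Thus \eqref{frequency} holds with $\kappa\lesssim r^{\gamma'}$, and $\log(1+I)+Cr^{\gamma'}$ is nondecreasing. It follows that $I$ has a finite limit $\nu$ as $r\to0$, and that
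\begin{equation}\label{doubling}
\frac{rH'}H\to2\nu,\qquad\frac FH\to\nu,\qquad\int_0^{r_0}\frac{GH-F^2}{H^2}\,\frac{dr}r<\infty.
\end{equation}
In particular $H(2r)\lesssim H(r)$. Since $H\lesssim r^2$, we have $\nu\geq1$. The identity
\[
G-2\nu F+\nu^2H=H\Big(\frac{GH-F^2}{H^2}+\Big(\frac FH-\nu\Big)^2\Big)
\]
shows that for every fixed $R$,
\begin{equation}\label{homogeneous}
\int_{\rho<Rr}|n(\xi_0)-\nu v|^2\,d\|S\|=o(r^2H(r))\qquad(r\to0).
\end{equation}

We also need pointwise bounds. Let $N(r)=\sup_{|x|\leq r}\sigma(x)\,\tau(x,\sigma(x))$. If $|x|=r$, then $|\mc|\lesssim r^{\gamma-2}N(2r)$ over $B(x,r/2)$ by \eqref{whitney}. So Lemma \ref{lemmaelliptic}(b) gives an admissible $u^*$ on this disc with
\begin{equation}\label{ustar}
|u-u^*|+r|Du-Du^*|\lesssim r^\gamma N(2r).
\end{equation}
By Lemma \ref{lemmaheight}, the height relative to $u^*$ over $B(x,r/4)$ is $\lesssim\sqrt{H(r)}+r^\gamma N(2r)$. This height exceeds $\ell\,\tau(x,\ell)$ whenever $B(x,\ell)$ is bad. Since also $\sigma_0\lesssim\sqrt H$, we obtain $N(r)\lesssim\sqrt{H(r)}+r^\gamma N(4r)$. As $H$ is doubling and $r^\gamma\to0$, iteration yields
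\begin{equation}\label{supbound}
N(r)\lesssim\sqrt{H(r)}.
\end{equation}

{\bf Step 4: Blow-ups at the vertex.}
Let $S^r$ be the image of $S$ under
\[
(x,y)\mapsto\Big(\frac xr,\ \frac{y-u(x)}{\sqrt{H(r)}}\Big).
\]
Given $r_k\to0$, the estimates \eqref{whitney}, \eqref{ustar}, and \eqref{supbound} allow us to apply Lemma \ref{lemmablowup} on $U=\Sigma_q$, with $b_k=\sqrt{H(r_k)}/r_k\lesssim r_k^\gamma$. So up to isometries, a subsequence of $S^{r_k}$ converges to a map $f:\Sigma_q\to\AQ(Y)$. The bound $H^*\leq2H$ prevents concentration at the vertex, so
\begin{equation}\label{normalization}
\int_{\Sigma_q(1)}|f|^2(1-|x|^2)^2\,dx=1.
\end{equation}
By the last estimate in \eqref{whitney}, $\sum f_i=0$.

By \eqref{homogeneous}, \eqref{firstorder}, and \eqref{badset}, the Lipschitz approximations $f_k$ satisfy $\partial_\rho(\rho^{-\nu}f_k)=o(b_k)$ locally in $L^2$. Hence $f$ is homogeneous of degree $\nu$. Together with Lemma \ref{lemmablowup}(b), this bounds $\sum_i\langle f_i,y_0\rangle^2$ on the annulus $\{1\leq|x|\leq2\}$ by a constant times its integral there. By Fact \ref{factfinite}, \emph{the range of $f$ is finite-dimensional}.

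Now Lemma \ref{lemmablowup}(c) and Fact \ref{factdir} apply. The exceptional set of $f$ is discrete and invariant under dilations, so it is empty. Lift everything to $\Sigma_{q\cdot Q!}$, which multiplies $H$ by a constant, and call this covering $\Sigma$. Then every blow-up has the form
\begin{equation}\label{sheets}
f=\sum_{j=1}^n\theta_j\cur{g_j},\qquad g_j=\rho^\nu(A_j\cos\nu\vartheta+B_j\sin\nu\vartheta),
\end{equation}
where $(\rho,\vartheta)$ are polar coordinates, $A_j,B_j\in Y$, and the graphs of the $g_j$ are disjoint. Since $f\neq0$ and $\sum\theta_jg_j=0$, we have $n\geq2$, and $e^{i\nu\vartheta}$ is single-valued on $\Sigma$. In particular, when $Q=1$ the bad discs cannot accumulate at the vertex.

\medskip
{\bf Step 5: Persistence of the sheets.}
Choose a blow-up $f$ for which the number $n\leq Q$ in \eqref{sheets} is as large as possible. Let $r_k$ be the corresponding scales. For each $k$ we regard the corresponding isometry as having been applied to $S$.

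Fix $\epsilon>0$ much smaller than the distances between the graphs of the $g_j$ over $\{1/8\leq|x|\leq8\}$. Call a scale $r$ \emph{adapted} if over $\{1/4\leq|x|\leq4\}$ the support of $S^r$ lies in the vertical $\epsilon$-neighborhoods of these graphs, and the part near $g_j$ has multiplicity $\theta_j$. For large $k$ the scale $r_k$ is adapted.

By \eqref{doubling}, $\sqrt{H(r/2)/H(r)}\to2^{-\nu}$. So if $r$ and $r/2$ are both adapted, the two decompositions of $S$ agree where they overlap. If for some large $k$ all of the scales $2^{-i}r_k$ are adapted, then over $\Sigma(r_k)$ the current $S$ is a sum of $n\geq2$ sheets with disjoint supports, as desired.

Suppose instead that for every large $k$ there is $s_k=2^{-i_k}r_k$ such that $r_k,r_k/2,\dots,s_k$ are adapted but $s_k/2$ is not. Over $\{s_k/4<|x|<4r_k\}$ we have $S=\sum S_j$, where $S_j$ is a $\theta_j$-sheet. Let $a_j$ be its barycenter.

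Take a blow-up $f'$ along $s_k$, using isometries which fix the range of $f$. It has at least one sheet near each $g_j$. By the maximality of $n$ it has exactly one, say $g_j'$, of multiplicity $\theta_j$. We will show that $g_j'=g_j$.

Let $r$ be one of the adapted scales, and let $\varphi$ be supported in $\{1/2\leq|x|\leq2\}$. Apply \eqref{barycenter} to $S_j$ and $u^*$, using a partition of unity. After rescaling, the coefficients of $L-\Delta$ are $O(r^\gamma)$, and so is $b$. Together with \eqref{ustar} and \eqref{supbound}, this gives
\begin{equation}\label{almostharmonic}
\Big|\int(a_j-u)\,\Delta[\varphi(x/r)]\,dx\Big|\lesssim r^\gamma\sqrt{H(r)}\,\|\varphi\|_{C^2}.
\end{equation}
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
c_j(r)=\int(a_j-u)\,\Delta\big[\chi(\rho/r)\,\rho^{-\nu}e^{-i\nu\vartheta}\big]\,dx\in Y\otimes\mathbb C.
\]
The integrand is supported in $\{r\leq\rho\leq2r\}$, since $\rho^{-\nu}e^{-i\nu\vartheta}$ is harmonic. Write $\Lambda(r)=r^{-\nu}\sqrt{H(r)}$. By \eqref{almostharmonic}, $|c_j(r)-c_j(r/2)|\lesssim r^\gamma\Lambda(r)$. Since $\Lambda(r/2)/\Lambda(r)\to1$, these errors decrease geometrically, and so
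\begin{equation}\label{conservation}
c_j(s_k)-c_j(r_k)=o(\Lambda(r_k)).
\end{equation}

On the other hand, Green's formula gives
\[
\frac{c_j(r_k)}{\Lambda(r_k)}\to-2\nu\int g_j(1,\vartheta)\,e^{-i\nu\vartheta}\,d\vartheta,
\]
and likewise for $s_k$ and $g_j'$. This integral determines $g_j$. Neither $f$ nor $f'$ is zero, so \eqref{conservation} shows that $g_j'=cg_j$ for a constant $c>0$ independent of $j$. By \eqref{normalization}, $c=1$.

Thus $S^{s_k}$ converges to $f$ locally uniformly on $\Sigma$. Since $f$ is homogeneous, so does $S^{s_k/2}$. But then $s_k/2$ is adapted for large $k$. This contradiction completes the proof. \qed

\section{Proof of Lemmas \ref{lemmacomparison} and \ref{lemmagehring} (Comparison and higher integrability)}\label{sectiontechnical}

\begin{proof}[Proof of Lemma \ref{lemmacomparison}(a)]
We follow the slicing argument of \cite{AK,DS1}. Let $\psi:Y\to\R$ be smooth and $1$-Lipschitz, and let $\Phi(x)=S_x(\psi(\cdot-u(x)))$. By \eqref{noboundary},
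\[
|D\Phi|(U)\lesssim\int_{U\times Y}(t+b)\,d\|S\|.
\]
By \eqref{mass}, $|D\Phi|(B(x,s))\lesssim\lambda s^2$ for $x\in K$. So by Poincar\'e's inequality, $\Phi$ is $C\lambda$-Lipschitz on its Lebesgue points in $K$.

A negative point of $S_x$ has $t\gtrsim1$, and so contributes $\gtrsim1$ to the density of $\mu$ at $x$. Hence $S_x\in\AQ(Y)$ for a.e.\ $x\in K$. Let $\psi$ run through a suitable countable family. Kantorovich duality then shows that $x\mapsto S_x-u(x)$ is $C\lambda$-Lipschitz on a subset of full measure in $K$. Extend it, and retract its values onto the ball of radius $b$, to get $f$.

The part of $S$ where $\zeta_0=0$ lies over a nullset. Nullsets of $K$ carry no mass, by \eqref{mass} and the definition of $K$. So $S$ agrees with the graph over $K$. Finally, the maximal theorem gives $|4B\setminus K|\lesssim\lambda^{-2}er^2$, which together with \eqref{firstorder} bounds the energy.
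\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmacomparison}(b)]
We first interpolate between $f$ and $g$, as in Luckhaus's lemma \cite{Luckhaus}. Triangulate the annulus $W'=(s+\eta/2)B\setminus sB$ by triangles of bounded shape whose size is a small multiple of their distance to $\partial W'$. Consider a vertex $x$ in the outer half, and let $B_x$ be the disc about $x$ whose radius $\ell$ is the local mesh size. By Poincar\'e's inequality, we can choose a value $f^*(x)$ of $f$ on $B_x$ with
\[
\int_{B_x}\GG(f,f^*(x))^2\lesssim\ell^2\int_{B_x}|Df|^2.
\]
In the inner half use $g$ instead of $f$.

For adjacent vertices $x,x'$, the quantity $\GG(f^*(x),f^*(x'))^2$ is then bounded by a constant times the integral of $|Df|^2+|Dg|^2$ over a disc of comparable size. If they lie in different halves, then $\ell$ is comparable to $\eta r$, and we must add the integral of $\GG(f,g)^2/\eta^2r^2$. Extend $f^*$ over the edges and then over the triangles by the Lipschitz extension theorem. Put $f^*=g$ inside $W'$ and $f^*=f$ outside. Then $\Lip f^*\lesssim\lambda/\eta\leq1$, we may assume $|f_i^*|\leq b$, and $\int_{W'}|Df^*|^2$ is bounded by a constant times the integral over $W$ in the statement.

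The difference between $S$ and the graph of $u+f$ has mass $\lesssim\lambda^{-2}er^2\leq e^{3/4}r^2$. So for some $s'\in(s+\eta/2,s+\eta)$, its slice over $\partial(s'B)$ is a cycle of mass $\lesssim\eta^{-1}e^{3/4}r$. By Fact \ref{factloops}, this cycle bounds a current of mass $\lesssim\eta^{-2}e^{3/2}r^2$. Adding that current to the graph of $u+f^*$ over $s'B$ produces a competitor for $S$. Comparing excesses, by means of \eqref{excess} and \eqref{firstorder}, gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmagehring}]
We use Gehring's method \cite{Gehring}. For $r\leq3/4$ put
\[
\Phi_r(\kappa)=\int_{(B_r\times Y)\cap\{t>\kappa\}}t^2\,d\|S\|.
\]
Let $C_1b\leq\kappa\leq\kappa_0$, where $C_1$ is large and $\kappa_0$ is small, and let $r\leq5/8$.

Suppose that $x\in B_r$ and that $\mu(B(x,\ell))>\kappa^2\ell^2$ for some $\ell\leq1/8$. By Lemma \ref{lemmaheight}, all such $\ell$ are $\lesssim b/\kappa$. Choose one which exceeds half of their supremum, and let $B=B(x,\ell)$. Then Lemma \ref{lemmacomparison} applies with $e=65\kappa^2$ and $\lambda=e^{1/8}$.

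Given $\eta$, choose $s$ so that $\int_W|Df|^2\lesssim\eta e\ell^2$. Take $g$ to be a constant value of $f$ with $\int_{4B}\GG(f,g)\lesssim\ell\int_{4B}|Df|$. The usual interpolation inequality, applied to the scalar function $\GG(f,g)$, gives
\[
\ell^{-2}\int_{4B}\GG(f,g)^2\leq\eta^3e\ell^2+C_\eta\ell^{-2}\Big(\int_{4B}|Df|\Big)^2.
\]
Therefore
\[
\kappa^2\leq C\big(\eta\kappa^2+b^2+\eta^{-2}\kappa^3\big)+C_\eta\Big(\ell^{-2}\int_{4B}|Df|\Big)^2.
\]
Fixing $\eta$ and then $C_1$ and $\kappa_0$, we obtain $\kappa\ell^2\lesssim\int_{4B}|Df|$. The set $4B\setminus K$ contributes only $O(e^{7/8}\ell^2)$ to this integral. So by \eqref{firstorder} and \eqref{mass}, there is a small $c>0$ such that
\[
\kappa\ell^2\lesssim\int_{(4B\times Y)\cap\{t>c\kappa\}}t\,d\|S\|.
\]

Over the points of $B_r$ for which there is no such $\ell$, we have $t\lesssim\kappa$ almost everywhere. Apply Vitali's lemma to the discs $4B$, and use $\mu(20B)\lesssim\kappa^2\ell^2$. With $r'=r+Cb/\kappa$ and a large constant $C_2$, we get
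\begin{align*}
\Phi_r(C_2\kappa)&\leq C\kappa\int_{(B_{r'}\times Y)\cap\{t>c\kappa\}}t\,d\|S\|\\
&\leq C_3\big(\Phi_{r'}(c\kappa)-\Phi_{r'}(C_2\kappa)\big)+\tfrac12\Phi_{r'}(C_2\kappa).
\end{align*}
Since $\Phi_r\leq\Phi_{r'}$, it follows that
\[
\Phi_r(C_2\kappa)\leq\frac{C_3}{C_3+1/2}\,\Phi_{r'}(c\kappa).
\]
Iterate this along $\kappa=C_1b\,(C_2/c)^j$. The total loss of radius is $O(1/C_1)\leq1/8$. Starting from $\Phi_{3/4}\lesssim b^2$, we find that $\Phi_{1/2}(\kappa)\lesssim b^2(b/\kappa)^{2\alpha}$ for some $\alpha\in(0,1/2]$ and all $b\leq\kappa\leq2$. As $t\leq2$, integrating against $\kappa^{\alpha-1}\,d\kappa$ proves the lemma.
\end{proof}

\end{document}
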